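\documentclass[journal,12pt,onecolumn]{IEEEtran}
\usepackage{cite,amsmath,amssymb,amsthm}
\newcommand\beq{\begin{equation}} \newcommand\eeq{\end{equation}}
\newcommand\bep{\begin{IEEEproof}} \newcommand\eep{\end{IEEEproof}}
\newcommand\mF{\mathcal F} \newcommand\mC{\mathcal C} \newcommand\mS{\mathcal S}
\newcommand\bE{\mathbb E} \newcommand\bG{\mathbb G}
\newcommand\re{\operatorname{Re}} \newcommand\im{\operatorname{Im}}
\newcommand\ve{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}
\title{A uniform improvement of the Elias-Plotkin and linear programming bounds for non-binary codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kaipa's hybrid Elias-Plotkin bound on the rate of non-binary codes is surpassed by bounds coming from linear programming and from classical-quantum channels. We improve on the optimum of both methods by an amount that is polynomial in all the parameters. For alphabet size $q\ge3$ and relative distance $0<\delta<\theta=1-1/q$, put $\Lambda=q/(\delta(\theta-\delta))$. The gain in rate is at least $\Lambda^{-C_0}$, where $C_0$ is an absolute constant. The gain over Delsarte's linear program holds at every length $n\ge\Lambda^{C_0}$, so the alphabet may grow with $n$. Apart from the value of $C_0$, the dependence of the gain on $\Lambda$ is best possible.
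\end{abstract}
\begin{IEEEkeywords} information rate, size of a code, Elias bound, linear programming bound.
\end{IEEEkeywords}

\section{Introduction}
Fix an alphabet $\mF$ with $q\ge3$ letters and put $\theta=1-1/q$. We write $A_q(n,d)$ for the largest size of a code in $\mF^n$ of minimum distance at least $d$, and
\[ \alpha(\delta)=\limsup_{n\to\infty} n^{-1}\log_q A_q(n,\lceil\delta n\rceil). \]
With $H_q$ the $q$-ary entropy function and $x_0=\frac{2q-3}{q(q-1)}$, Kaipa \cite{Kaipa} proved that $\alpha\le\alpha_{EP}$, where
\[ \alpha_{EP}(x)=\begin{cases}1-H_q(\theta-\sqrt{\theta^2-x\theta})&\text{if } x\in[0,x_0],\\
(\theta-x)\frac{(q-1)H_q(1)}{q-2}&\text{if } x\in[x_0,\theta].\end{cases} \]
He also showed that $\alpha_{EP}$ is convex and lies below the Elias and Plotkin bounds. In particular it is at most $1-H_q(x/2)$ and at most $1-x/\theta$.

Stronger bounds come from two sources. The first is Delsarte's linear program \cite{Del,MRRW}. We denote its optimum by $D_q(n,d)$ and put
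\[ \alpha_{LP}(\delta)=\liminf_{n\to\infty} n^{-1}\log_qD_q(n,\lceil\delta n\rceil). \]
Linear programming also underlies the non-binary bounds of Aaltonen \cite{Aalt} and of Ben-Haim and Litsyn \cite{BL}.

The second source appeared in 2026, when the binary bounds of \cite{MRRW} were improved in \cite{OAI} and by Alrabiah and Guruswami \cite{AG}. The latter derive bounds from classical-quantum channels, for every $q$. Let $\alpha_{cq}$ be the infimum over all channels. Akhiiarov, Boyvalenkov, Cherkashin and Raigorodskii \cite{ABCR} showed that $\alpha_{cq}$ improves the bound of \cite{BL}, and that
\beq\label{eq:cq} \alpha_{cq}(\delta)=\inf\Big\{1+S(G)-S(G_0):\ \sum_{x\ne x'}\|(G^{1/2})_{xx'}\|_F^2<\delta\Big\}. \eeq
Here $G$ runs over positive semidefinite matrices of trace one with blocks indexed by $\mF\times\mF$, $G_0$ is the block diagonal part of $G$, and $S$ is von Neumann entropy to base $q$. The classical channel used in Lemma \ref{cancel} below shows that $\alpha_{cq}\le\alpha_{EP}$. For binary codes, Salmon \cite{Sal1,Sal2} computed $\alpha_{LP}$ and proved that it equals $\alpha_{cq}$.

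We go below both optima by an amount that is controlled uniformly in $q$, $\delta$ and $n$. For $0<\delta<\theta$ let
\[ \Lambda=\frac{q}{\delta(\theta-\delta)}. \]

\begin{theorem}\label{finite} (finite length bound)
There is an absolute constant $C_0$ such that, for all $q\ge3$, $\delta\in(0,\theta)$ and $n\ge\Lambda^{C_0}$,
\[ A_q(n,\lceil\delta n\rceil)\le q^{-n\Lambda^{-C_0}}\,D_q(n,\lceil\delta n\rceil). \]
\end{theorem}

\begin{theorem}\label{asym} (asymptotic bound)
With the same $C_0$, for all $q\ge3$ and $\delta\in(0,\theta)$,
\[ \alpha(\delta)\le\min\{\alpha_{LP}(\delta),\alpha_{cq}(\delta)\}-\Lambda^{-C_0}\le\alpha_{EP}(\delta)-\Lambda^{-C_0}. \]
\end{theorem}

For example, there is an absolute $a>0$ such that $A_q(n,d)\le\exp(-n^{0.99})D_q(n,d)$ whenever $3\le q\le n^a$ and $n^{1-a}\le d\le\theta n-n^{1-a}$. We have not computed $C_0$. The proof gives a large value, so the gain is numerically very small.

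The idea is that the distance distribution of a code near the linear programming bound must oscillate. Some of this oscillation occurs at relative distances $w$ for which $\alpha_{EP}(w)$ is smaller than the rate. At those distances the Elias-Plotkin argument leaves exponentially large local subcodes, and an exponential sum estimate for these subcodes excludes the oscillation. The extremal function that we use, and its relation to $D_q(n,d)$, are $q$-ary versions of Salmon's obstacle problem \cite{Sal1,Sal2}.

In section \ref{ext} we study the extremal function, and in section \ref{dist} the distance distribution. Section \ref{proofs} contains the proofs of the theorems, and section \ref{gap} discusses their sharpness. A lemma on polynomials is proved in the appendix.

\section{An extremal function}\label{ext}
Logarithms without a base are natural. For complex $y=e^{t+i\omega}$ put
\[ u_0=\frac{1+(q-1)y}{q},\qquad u_1=\frac{1-y}{q},\qquad s=\frac{u_1}{u_0}. \]
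The map $y\mapsto s$ is an involution. A polynomial of degree at most $n$ has two expansions
\[ P(y)=\sum_kP_ky^k=\sum_j\tilde P_ju_0^{n-j}u_1^j=u_0^n\tilde P(s). \]
In its dual form \cite{Del}, $D_q(n,d)$ is the minimum of $q^nP(0)/P(1)$ over all $P$ with $P(1)>0$, all $\tilde P_j\ge0$, and $P_k\le0$ for $k\ge d$. For $0<\lambda<1$ we have $u_i(\lambda y)=\lambda u_i+\frac{1-\lambda}{q}(u_0+(q-1)u_1)$. Hence, if all $\tilde P_j\ge0$, the polynomial $P^\lambda(y)=P(\lambda y)$ satisfies
\beq\label{eq:tilt} (\widetilde{P^\lambda})_j\ge\lambda^n\tilde P_j. \eeq

Let $T=\{|y|=1\}$, $T'=\{|s|=1\}$ and $m=q-2$. Then $T'$ is the circle
\beq\label{eq:circle} 2\re y=-m|y|^2. \eeq
It lies in the closed left half-plane, and $|s|>1$ inside it. In the $s$-plane the roles of $T$ and $T'$ are exchanged.

Let $\mS$ be the class of subharmonic functions on $\mathbb C$ with $h\le\log^+|y|+O(1)$. Put $h_0=\log|u_0|$ and $\tilde h(s)=h(y)-h_0(y)$, so that $h\mapsto\tilde h$ is a bijection of $\mS$. We call $h\in\mS$ \emph{$R$-admissible} if $h\le0$ on $T$ and $\tilde h\le R\log q$ on $T'$. The second condition says that $h\le(R-1)\log q+\log|1-y|$ on $T'$. Both theorems will follow from the next result.

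\begin{proposition}\label{main}
There is an absolute constant $C_1$ with the following property. Suppose that some $R$-admissible $h$ satisfies
\beq\label{eq:hyp} \max_{|y|=r}h(y)\ge\delta\log r-\Lambda^{-C_1},\qquad 0<r\le1. \eeq
Then $A_q(n,\lceil\delta n\rceil)\le q^{(R-\Lambda^{-C_1})n}$ for all $n\ge\Lambda^{C_1}$.
\end{proposition}

\emph{Standing assumption and conventions.} Suppose that the proposition is false, and take a counterexample $(q,\delta,R,h,n,\mC)$ for each of $C_1=1,2,\dots$, where $\mC$ is the code. Until the proposition is proved, all statements refer to terms far enough along this sequence.

A \emph{constant} is a quantity lying between $\Lambda^{-A}$ and $\Lambda^A$ for some fixed $A$. A quantity is $o(1)$ if, for every fixed $A$, its modulus is eventually below $\Lambda^{-A}$. We write $o(n)=n\cdot o(1)$. The letters $c,C$ denote small and large constants. They may change from line to line, and may depend on constants chosen earlier but not on those chosen later. Thus $C\cdot o(1)$, fixed positive powers of $o(1)$, and $n^{-1}\log n$ are all $o(1)$. In this notation $|\mC|\ge q^{(R-o(1))n}$.

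We use two standard facts from potential theory. First, prescribe continuous upper bounds on finitely many compact circular arcs and segments. Then there is a largest $U\in\mS$ obeying them, called the \emph{envelope}. It is continuous, and up to an additive term it equals $\int\log|y-\zeta|\,d\mu(\zeta)$. Here $\mu$ is a probability measure on the \emph{contact set}, where some bound is attained \cite{Rans,ST}.

The second fact is the regularity theorem for the thin obstacle problem \cite{Caf}, \cite[Ch.~9]{PSU}. Let $u$ be continuous and subharmonic in the unit disc, at most $0$ on a diameter, and harmonic except where it vanishes on that diameter. Then $u$ is $C^{1,\beta}$ on each closed half of the disc of radius $1/2$. The exponent $\beta>0$ is absolute, and the norm is at most an absolute multiple of $\sup|u|$.

\begin{lemma}\label{sym}
Let $U$ be an envelope for constraints that are symmetric under conjugation. Suppose that they consist of a single numerical bound on $T$, possibly with a short arc about $1$ removed, and of constraints in $\re y\le0$. Then $U(y)\le U(|y|)$.
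\end{lemma}
\bep We use polarization. Let $W(y)=U(-\bar y)-U(y)$ on $\re y>0$. If $W(y)>0$ then $y$ is not a contact point, since otherwise $-\bar y$ would obey the same bound. So $W$ is subharmonic where it is positive. It vanishes on the boundary and at infinity, and hence $W\le0$.

Now let $0<\tau<\pi/2$ and consider $U(ye^{i\tau})-U(ye^{-i\tau})$ on the first quadrant. It is subharmonic where it is positive, for the same reason. It vanishes on the real axis and at infinity, and it is at most $0$ on the imaginary axis by the first step. So it is at most $0$ everywhere in the quadrant. Taking $y=re^{i\tau}$ gives the lemma.
\eep

Let $V$ be the largest $R$-admissible function. Lemma \ref{sym}, applied in both planes, and \eqref{eq:hyp} give
\beq\label{eq:V} V(y)\le V(|y|),\qquad \tilde V(s)\le\tilde V(|s|),\qquad V(r)\ge\delta\log r-o(1)\quad(0<r\le1). \eeq
In particular $V(e^t)$ is convex in $t$. We also have $h_0\le V\le\log^+|y|$, $V(1)=0$ and $V(0)\le(R-1)\log q$.

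For $t\le0$ the maximum principle gives $V(e^t)\le R\log q+h_0(e^t)\le R\log q+\theta t+t^2$. Together with \eqref{eq:V} this shows that $R\ge c$. The Singleton bound gives $R\le1-c$. Hence the number $w_E$ defined by $\alpha_{EP}(w_E)=R$ lies in $[c,\theta-c]$.

Let $w_-$ and $w_+$ be the derivatives $\partial V/\partial t$ on $T\setminus T'$, taken from the inside and the outside. They are continuous, and they agree where $V<0$. Put $y_1=i$ for $q=3,4$ and $y_1=-1$ for $q\ge5$. Let $T_1$ be the upper arc of $T$ from $1$ to $y_1$. Its distance from $T'$ is at least $1/3$, so the regularity theorem applies near $T_1$ with absolute constants. By \eqref{eq:V} and $V\ge h_0$,
\[ w_-(1)\le\delta+o(1),\qquad \bar w:=w_+(1)\ge\theta. \]
If $w_+-w_-\ge c$ at a point of $T_1$, then $V=0$ on an arc of constant length around it. By Schwarz reflection, the restrictions of $V$ to the two sides then extend to harmonic functions $V_\pm$ within a constant distance of that point. Their first and second derivatives are bounded by $C$. This applies in particular at $y=1$.

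\begin{lemma}\label{arc}
Within a small constant distance of $T_1$ there is an arc $\Gamma_0\subset T$ of constant length on which
\[ V=0,\qquad \im y\ge c,\qquad w_E+c\le w_-\le\theta-c,\qquad w_+-w_-\ge c. \]
\end{lemma}
\bep Let $z,\zeta$ lie on the circle \eqref{eq:circle}, with $a=|\zeta|^2<1$ and $b=|z|^2<1$. From $z^2+mbz+b=0$ we obtain
\[ N:=(z-\zeta)(z-\bar\zeta)=\frac{(b-a)z^2}{b},\qquad D:=(1-\zeta z)(1-\bar\zeta z)=1-ab+ma(1-b)z, \]
\beq\label{eq:D} |D|^2=(1-ab)^2-m^2ab(1-a)(1-b)\le1. \eeq
If $b>a$ and $\im z>0$, differentiating the products that define $N$ and $D$ gives
\beq\label{eq:ang} \frac{\partial\log|N/D|}{\partial\arg z}=ma\im z\left(\frac1{b-a}+\frac{(1-a)(1-b)-(b-a)}{|D|^2}\right)\ge0, \eeq
because $|D|\ge|N|=b-a$.

We also use $\Phi(y)=\frac12\log((1+(q-1)|y|^2)/q)$. It vanishes on $T$, where $\partial_t\Phi=\theta$, and $\tilde\Phi(s)=\frac12\log(1+(q-1)|s|^2)$.

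\emph{Step 1: On the maximal arc of $T$ through $1$ where $V=0$, we have $w_+\ge\theta$. If this arc has endpoints, then $w_-\ge\theta$ there.}

If $R\ge1/2$ then $V\ge\Phi$. So $V=0$ on $T$ and $w_+\ge\theta$.

Let $R<1/2$. Then $V\ge\Phi+(R-\frac12)\log q$, with equality on $T'$. In particular $V<0$ on $T\cap T'$, and $V$ is smooth up to $T'$ from the side $|s|<1$. Consider $\partial_\omega V$ on $\{\im y>0,\ |s|<1\}$. It vanishes on the real axis, at infinity and at the contact points on $T$, and it is harmonic elsewhere. It is at most $0$ on $T'$, because $V-\Phi$ is minimal there and increasing $\omega$ leads out of the region. Hence $\partial_\omega V\le0$ throughout.

It follows that the contact set in $|s|<1$ is a single arc of $T$, along which $w_+$ does not increase with $|\omega|$. If this arc is all of $T$, then $q\ge5$, $V=\log|y|$ outside $T$, and $w_+=1$. Otherwise write
\[ \tilde V(s)=R\log q+\int\log\left|\frac{s-\zeta}{1-\bar\zeta s}\right|d\mu(\zeta),\qquad |s|<1, \]
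where $\mu$ is symmetric and is carried by the image of the arc. By \eqref{eq:ang}, $\partial(\tilde V-\tilde\Phi)/\partial\arg s\ge0$ at the points of $T$ just beyond the endpoint with $\im s>0$. By continuity the same holds at the endpoint. There the derivative of $V-\Phi$ along $T$ vanishes, and increasing $\arg s$ leads transversally into $|y|>1$. So $w_-=w_+\ge\theta$ at the endpoint, which completes Step 1.

\emph{Step 2: If $V(y_1)=0$, then $w_-(y_1)\ge w_E+c$.}

For $q\ge5$ let $K=T'$ and $\tau_0=1/q$. For $q=3,4$ let $K=\{y\in T':|y|^2\le2/(2+m^2)\}$ and $\tau_0=1/6$. Let $U$ be the largest nonpositive subharmonic function on the unit disc that obeys the admissibility bound on $K$. Then $V\le U$, and
\[ U(y)=\int\log\left|\frac{y-\zeta}{1-\bar\zeta y}\right|d\nu(\zeta) \]
for a symmetric measure $\nu$ on $K$. Let $v$ be its mass. The mean of the Poisson kernels of $\zeta$ and $\bar\zeta$ at $y_1$ is $(1-a)/(1+a-ma)$ if $y_1=-1$, and $(1-a^2)/((1-a)^2+m^2a^2)$ if $y_1=i$. In both cases it is at least $1$ on $K$. Hence $w_-(y_1)\ge\partial_tU(y_1)\ge v$. Also, by \eqref{eq:D},
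\beq\label{eq:pot} \int\log|y-\zeta|\,d\nu(\zeta)\le(R-1)\log q+\log|1-y|,\qquad y\in K. \eeq

Put $\tau=\min\{w_E/2,\tau_0\}$, $\kappa^2=\tau/((q-1)(1-\tau)^2)$ and $y(z)=\kappa(z^2-1)/(z+m\kappa)$. Here $m\kappa<1$. For $|z|=1$ the point $y(z)$ satisfies \eqref{eq:circle} and $|y(z)|\le2\kappa$, so it lies in $K$. We average \eqref{eq:pot} over $|z|=1$ by Jensen's formula. The mean of $\log|y(z)-\zeta|$ is at least $\log\kappa$. The zeros of $1-y(z)$ are $\sqrt{(q-1)/\tau}$ and $-\sqrt{(q-1)\tau}$, so the mean of $\log|1-y(z)|$ is $-\log(1-\tau)$. Thus $(1-R)\log q\le J(v)$, where
\[ J(w)=-(1-w)\log(1-\tau)+\frac w2\log\frac{q-1}{\tau}. \]

We have $J(2\tau)\le H_q(\tau)\log q-\tau^2\le(1-\alpha_{EP}(2\tau))\log q-c$. If $\tau=\tau_0$, then also $J(\theta)\le\log q-c$. Indeed $J(\theta)\le\theta\log q$ for $q\ge5$, while $J(\theta)<0.9$ for $q=3$ and $J(\theta)<1.2$ for $q=4$. Since $1-\alpha_{EP}$ is concave, in all cases $J(w_E)\le(1-R)\log q-c$. The slope of $J$ is $-\log\kappa\in(0,C]$, and so $v\ge w_E+c$.

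\emph{Step 3.} By Steps 1 and 2, $V=0$ and $w_+\ge\theta$ on a subarc of $T_1$ that runs from $1$ to a point where $w_-\ge w_E+c$. Since $w_-(1)\le\theta-c$, some point of this subarc has $w_E+c\le w_-\le\theta-c$, for a smaller $c$. H\"older continuity gives the arc $\Gamma_0$ near that point.
\eep

The next lemma, proved in the appendix, passes from envelopes to polynomials. In it, $U$ is either $V$ or a modified envelope. In the modified envelope the constraint on $T$ is replaced by $h\le V$ on a symmetric closed curve $T^*\subset\{1\le|y|\le2\}$. This curve consists of boundedly many arcs and segments of constant length, and agrees with $T$ within a constant distance of the real axis.

\begin{lemma}\label{poly}
Let $\xi$ be a small constant and $I=[n^{-2},n^2]$. The following statements hold, also with $n$ replaced by any integer in $[n/2,n]$.
\begin{enumerate}
\item There is a real polynomial $p$ of degree $n$ with $|p|\le e^{n(U+\xi)}$ on $\mathbb C$, $p\ge e^{n(U-\xi)}$ on $[0,1]$, and $\tilde p_j\ge e^{-\xi n}\min_{r\in I}e^{n\tilde U(r)}r^{-j}$ for all $j$.
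\item If $U=V$, we may also require $p_k\ge e^{-\xi n}\min_{r\in I}e^{nV(r)}r^{-k}$ for all $k$, and $p_{k-1}\ge(1-\xi)p_k$ for $k\ge\delta n$.
\item Let $B$ be a rectangle in the coordinates $(t,\omega)$, centred on $\Gamma_0$, whose sides are small constants. There is a polynomial $f$ of degree at most $n$ with $|f|\le e^{n(V+\xi)}$ on $\mathbb C$, and $|f|\ge e^{n(V-\xi)}$ within a constant distance of $\partial B$.
\end{enumerate}
\end{lemma}

\section{The distance distribution}\label{dist}
Let $(A_k)$ be the distance distribution of $\mC$, with $A_0=1$, and let $\rho=|\mC|/q^n$. Put
\[ g_k=\frac{A_k}{\rho\binom nk(q-1)^k},\qquad L(P)=\sum_kg_kP_k=\sum_j\tilde g_j\tilde P_j. \]
Then $\tilde g_0=1$, and Delsarte's inequalities say that $\tilde g_j\ge0$. Also $g_0\le q^{(1-R)n}e^{o(n)}$, and $g_k=0$ for $0<k<\delta n$.

\begin{lemma}\label{apriori}
We have $g_k\le e^{o(n)}$ for $1\le k\le\bar wn$. For every $P$ of degree at most $n$ and $0<t_0\le c$,
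\begin{align}
\sum_{k>\bar wn}g_k|P_k|&\le e^{Ct_0^2n+o(n)}\sup_{|y|\ge e^{t_0}}|P(y)|e^{-nV(y)},\label{eq:far}\\
|L(P)|&\le e^{o(n)}\sup_s|\tilde P(s)|e^{-n\tilde V(|s|)}.\label{eq:dual}
\end{align}
\end{lemma}
\bep Take $p$ of degree $n-1$ from Lemma \ref{poly} with $U=V$. Put $\lambda=1-2\xi$ and $F(y)=(1-y)p(\lambda y)$. Then $-F_k\ge\xi\lambda^np_{k-1}$ for $k\ge\delta n$. Also $\tilde F_0=0$, and $\tilde F_j\ge\lambda^n\tilde p_{j-1}$ by \eqref{eq:tilt}. The two expressions for $L(F)$ give
\[ \sum_{k\ge\delta n}g_k|F_k|+\sum_j\tilde g_j\tilde F_j=g_0p(0)\le e^{\xi n+o(n)}. \]
For $r\in I$, shifting both the degree and the index by one costs a factor of at most $qn^2$. Since $\xi$ is an arbitrary small constant,
\[ g_k\le e^{o(n)}\sup_{r>0}r^ke^{-nV(r)},\qquad \tilde g_j\le e^{o(n)}\sup_{r>0}r^je^{-n\tilde V(r)}. \]
(For $j=0$ use $\tilde V(0)=0$.) The second bound and Cauchy's estimate give \eqref{eq:dual}.

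For $k\ge\delta n$, the radii $r\le1$ contribute at most $e^{o(n)}$ to the first supremum, by \eqref{eq:V}. For $t\ge0$ we have $V(e^t)\ge\bar wt$. This proves the first assertion. Finally, let $w=k/n>\bar w$ and $0\le t\le t_0$. Then
\[ wt-V(e^t)\le(w-\bar w)t_0\le wt_0-V(e^{t_0})+Ct_0^2. \]
So the supremum may be restricted to $r\ge e^{t_0}$ at the cost of a factor $e^{Ct_0^2n+o(n)}$. Cauchy's estimate and \eqref{eq:V} now give \eqref{eq:far}.
\eep

Let $b_w(k)=\binom nkw^k(1-w)^{n-k}$. We measure the oscillation of $g$ near $k=wn$ by
\[ \Psi(w,y)=\sum_{1\le k\le\bar wn}g_kb_w(k)y^{-k}. \]
The next lemma is the one that goes beyond Delsarte's inequalities. Its last step combines H\"older's inequality with Lindsey's lemma, as in Bourgain's two-source extractor \cite{Bou}.

\begin{lemma}\label{cancel}
Let $w_E+c\le w\le\theta-c$. Let the prime $Q$ be a sufficiently large constant, and let $y\ne1$ satisfy $y^Q=1$. Then $|\Psi(w,y)|\le e^{-\eta n}$ for a constant $\eta$ independent of $w$ and $y$.
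\end{lemma}
\bep Otherwise $|\Psi(w,y)|\ge e^{-o(n)}$ along a subsequence, for suitable $w$ and $y$. We have $\sum_kg_kb_\theta(k)=1$, and $b_{w'}(k)\le e^{-cn}b_\theta(k)$ for $k\ge\theta n$ and $w'\le w$. With Lemma \ref{apriori} this gives
\beq\label{eq:bin} \sum_{k>\theta n}g_kb_{w'}(k)\le e^{-cn},\qquad \sum_{k\ge1}g_kb_{w'}(k)\le e^{o(n)}\qquad(w'\le w). \eeq

\emph{Step 1: Passing to a local subcode.} Let $w^*=\min\{w,x_0\}$. Consider the channel that erases a letter with probability $1-(\theta-w)/(\theta-w^*)$, and otherwise acts as the $q$-ary symmetric channel with error probability $\theta-\sqrt{\theta^2-w^*\theta}$. For a uniform input its mutual information, to base $q$, is $\alpha_{EP}(w)$. Two independent samples from the posterior differ with probability $w$. All posterior probabilities are at least a constant $\pi_0$.

Send a uniform word of $\mF^n$ through this channel. Let $Y$ be the output and $\pi_Y$ the posterior, which is a product measure. Let $R'=(R+\alpha_{EP}(w))/2$, and note that $R-R'\ge c$. Call $x$ \emph{typical} if $\pi_Y(x)\le q^{(R'-1)n}$. By Hoeffding's inequality, a sample from $\pi_Y$ is atypical with probability at most $e^{-cn}$ on average over $Y$. Put $\mu_Y(x)=\pi_Y(x)/\rho$ for typical $x\in\mC$, and $\mu_Y(x)=0$ otherwise. Then
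\beq\label{eq:diag} \bE\sum_x\mu_Y(x)^2\le q^{(R'-1)n}/\rho\le e^{-cn}. \eeq

Let $X,X'$ be independent samples from $\pi_Y$. The channel is invariant under the isometries of $\mF^n$. Therefore
\[ \bE\sum_{d(x,x')=k}\mu_Y(x)\mu_Y(x')=g_k\Pr[\,d(X,X')=k,\ X\text{ and }X'\text{ typical}\,]. \]
Without the typicality condition this probability is $b_w(k)$. Put $\Theta_Y=\sum_{x,x'}\mu_Y(x)\mu_Y(x')y^{-d(x,x')}$. Lemma \ref{apriori}, \eqref{eq:bin} and \eqref{eq:diag} show that $|\bE\Theta_Y-\Psi(w,y)|\le e^{-cn}$. So $\bE|\Theta_Y|\ge e^{-o(n)}$.

Obtain $\mu_Y^\sigma$ from $\mu_Y$ by keeping each letter with probability $\sigma$, and otherwise resampling it from its marginal $\pi_{Y,i}$. Then
\[ Z_Y:=\sum_x\frac{\mu_Y^\sigma(x)^2}{\pi_Y(x)}=\sum_{x,x'}\mu_Y(x)\mu_Y(x')\prod_i\Big(1-\sigma^2+\sigma^2\frac{1[x_i=x_i']}{\pi_{Y,i}(x_i)}\Big). \]
Choose a small constant $\sigma$, independent of $Q$. By \eqref{eq:diag}, the terms with $x=x'$ have expectation at most $e^{-cn}(1+\sigma^2/\pi_0)^n\le1$. The other terms have expectation at most $\sum_{k\ge1}g_kb_{(1-\sigma^2)w}(k)\le e^{o(n)}$. Hence some $Y$ has $|\Theta_Y|\ge e^{-o(n)}Z_Y>0$.

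Fix this $Y$, drop it from the notation, and scale $\mu$ to be a probability measure. Both $\Theta$ and $Z$ are quadratic in $\mu$, and now $|\Theta|\le1\le Z$. Therefore
\beq\label{eq:local} |\Theta|\ge e^{-o(n)},\qquad Z\le e^{o(n)}. \eeq

\emph{Step 2: Sums of codewords are well spread.} Assume that $Q>\max\{q,(30/\sigma)^{10}\}$. Let $\bG\subset\mathbb F_Q^q$ consist of the vectors with sum zero, and let $M=|\bG|=Q^{q-1}$. Let $e(x)\in(\mathbb F_Q^q)^n$ be obtained by replacing each letter of $x$ with its indicator vector. Put
\[ l=\lceil Q^2\pi_0^{-2}\log M\rceil,\qquad \xi=1/(60l), \]
which are constants. Let $S=\sum_{i=1}^l(e(X_i)-e(X_i'))\in\bG^n$, where the $2l$ words are independent with law $\mu$. Define $S^\pi$ in the same way with $\pi$ in place of $\mu$. In each position, the nontrivial Fourier coefficients of $S^\pi$ have modulus at most $(1-\pi_0^2/Q^2)^l\le1/M$. So $S^\pi$ takes no value with probability above $(2/M)^n$.

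We compare the two sums by a blowing-up argument (cf.\ \cite{Mar}). If $\mu^\sigma(B)\ge e^{-\xi^2n}$, then $\pi(B)\ge e^{-3\xi^2n}$ by Cauchy-Schwarz and \eqref{eq:local}. By the bounded differences inequality, the $3\xi n$-neighbourhood of $B$ then has $\pi$-measure at least $1-e^{-\xi^2n}$. By Strassen's theorem \cite{Str}, $\mu^\sigma$ and $\pi$ can be coupled to differ in at most $3\xi n$ positions, except with probability $e^{-\xi^2n}$.

Let $G\in\bG^n$ be independent noise, defined as follows. In each position its first $q-1$ entries are independent integers $z$, with probabilities proportional to $(1-\sigma/2)^{|z|}$, reduced modulo $Q$. Let $N(\cdot|x)$ be the law of $e(x)+G$ in a single position. Then $N(\cdot|x)\ge(1-\sigma)N(\cdot|x')$ for all letters $x,x'$. Hence
\[ \sigma^{-1}\Big(N(\cdot|x)-(1-\sigma)\sum_{x'}\pi_i(x')N(\cdot|x')\Big) \]
is a channel. Applied in every position, it takes $\mu^\sigma$ to the law of $e(X)+G$ with $X\sim\mu$. It takes $\pi$ to the same law with $X\sim\pi$. These two laws therefore inherit the coupling. The coupling also survives negation and the addition of an independent vector, and $G$ is symmetric. Replacing the $2l$ words one at a time, we couple $S+G$ and $S^\pi+G$ to differ in at most $n/10$ positions, except with probability $2le^{-\xi^2n}$.

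By Markov's inequality for $\sum|z|$, with probability at least $1/2$ the noise lies in a fixed set $D$ of size at most $(30/\sigma)^{(q-1)n}\le M^{0.1n}$. Let $B$ be the set of values that $S$ takes with probability at least $M^{-0.6n}$. The $n/10$-neighbourhood of $B+D$ has at most $2^nM^{0.8n}$ elements. Hence
\beq\label{eq:spread} \Pr[S\in B]\le2\big(4^nM^{-0.2n}+2le^{-\xi^2n}\big)\le e^{-cn}. \eeq

\emph{Step 3: Cancellation.} We have $d(x,x')\equiv n-\langle e(x),e(x')\rangle\pmod Q$. Let $\varphi(v)=\bE\,y^{\langle v,e(X)\rangle}$ with $X\sim\mu$, and let $S'$ be an independent copy of $S$. H\"older's inequality, used twice, gives
\[ |\Theta|^{2l}\le\bE|\varphi(e(X))|^{2l}=\bE\varphi(S),\qquad |\Theta|^{4l^2}\le\bE|\varphi(S)|^{2l}=\bE\,y^{\langle S,S'\rangle}. \]
Since $Q\nmid q$, the inner product is nondegenerate on $\bG$. So the matrix $(y^{\langle v,v'\rangle})_{v,v'\in\bG^n}$ has norm $M^{n/2}$. The last expectation is thus at most $2\Pr[S\in B]+M^{0.5n-0.6n}\le e^{-cn}$. Since $l$ is a constant, this contradicts \eqref{eq:local}.
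\eep

\begin{lemma}\label{between}
For each constant $\kappa$ there is a constant $\eta$ such that $|\Psi(w,y)|\le e^{-\eta n}$ whenever $y\in\Gamma_0$ and $w_-(y)+\kappa\le w\le w_+(y)-\kappa$.
\end{lemma}
\bep Let $\ell(z)=1-w+wz/y$, so that $\ell^n$ has coefficients $b_w(k)y^{-k}$. Let $B=\{ye^{t+i\phi}:|t|\le a^2,\ |\phi|\le a\}$. Here $a$ is a small constant, on which $c$ and $C$ will not depend. On the rectangle of twice this size, Taylor expansion gives $V\ge wt+(\kappa-Ca)|t|$, and hence
\[ V-\log|\ell|\ge c(|t|+\phi^2). \]
Take $f$ from Lemma \ref{poly}, with $\xi$ small compared with $ca^2$, and define the polynomial
\[ P(z)=\frac1{2\pi i}\oint_{\partial B}\frac{\ell(\zeta)^n}{f(\zeta)}\,\frac{f(\zeta)-f(z)}{\zeta-z}\,d\zeta. \]
Cauchy's formula gives
\beq\label{eq:packet} |P-1_B\,\ell^n|\le e^{n(V-ca^2)}\quad\text{on }\mathbb C. \eeq
For $z$ close to $\partial B$ one first moves the contour slightly; there $\ell^n$ itself obeys this bound.

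The circle $|s|=|s(y)|$ crosses $T$ at $y$ at an angle of at least $c$, because $\im y\ge c$. Along this circle the slope of $\tilde V$ jumps up by at least $c$ at $y$, and the second derivative is bounded by $C$ on both sides. So the maximum of $\tilde V$ on the circle exceeds its value at $y$ by at least $c$. For small $a$, \eqref{eq:V} then gives $\tilde V(s)\le\tilde V(|s|)-c$ on $B$. By \eqref{eq:dual} and \eqref{eq:packet}, $|L(P)|\le e^{-ca^2n}$.

It remains to compare $L(P)$ with $\Psi(w,y)$. On $T$ we have $|P-\ell^n|\le e^{-ca^2n}$. So the terms of $L(P)$ with $1\le k\le\bar wn$ sum to $\Psi(w,y)$, with error at most $e^{-ca^2n+o(n)}$. The term $k=0$ obeys the same bound. By \eqref{eq:far} with $t_0=2a^2$, the remaining terms contribute at most $e^{(Ca^4-ca^2)n+o(n)}$. Taking $a$ small completes the proof.
\eep

\begin{lemma}\label{open}
Let $c\le w_0\le1-c$ and $y_0\in T$. Suppose that $|\Psi(w,y_0)|\le e^{-\eta n}$ for $|w-w_0|\le c$, where $\eta$ is a constant. Then $|\Psi(w,y)|\le e^{-cn}$ for all real $w$ and complex $y$ within a small constant distance of $w_0$ and $y_0$.
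\end{lemma}
\bep Let $F(u)=e^{-w_0nu}\Psi(w_0,y_0e^{-u})$. Then
\[ \Psi(w,y)=F(u)e^{w_0nu}\Big(\frac{1-w}{1-w_0}\Big)^n,\qquad\text{where } e^u=\frac{w(1-w_0)y_0}{w_0(1-w)y}. \]
Let $r$ be a small constant with $r^2\le\eta/12$. On $|u|\le r$ we have $|F|\le e^{2r^2n}$, by Lemma \ref{apriori}. On the real diameter we have $|F|\le e^{(2r^2-\eta)n}$. The two constants theorem gives $|F|\le e^{(2r^2-\eta/3)n}\le e^{-\eta n/6}$ for $|u|\le r/2$. The lemma follows from the displayed identity.
\eep

\section{Proofs of theorems \ref{finite} and \ref{asym}}\label{proofs}
\subsection{Proof of Proposition \ref{main}}
Choose the prime $Q$ so large that Lemma \ref{cancel} applies and that a $Q$-th root of unity $y_0$ lies in the middle half of $\Gamma_0$. Put $w_0=w_-(y_0)$. By Lemmas \ref{cancel} and \ref{open} there is a constant $r$ with $|\Psi(w,y)|\le e^{-cn}$ for $|w-w_0|\le r$ and $|y-y_0|\le r$. Let $\Gamma\subset\Gamma_0$ be an arc of small constant length, centred at $y_0$, on which $|y-y_0|\le r/2$ and $|w_--w_0|\le r/2$. By Lemmas \ref{between} and \ref{open}, for each constant $\kappa\le r/2$ there is a constant $\eta$ with
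\beq\label{eq:quiet} |\Psi(w,y)|\le e^{-\eta n}\quad\text{if } y'\in\Gamma,\ |y-y'|\le\eta,\ w_0-r\le w\le w_+(y')-\kappa. \eeq
Everything done near $\Gamma$ below is also done near its conjugate.

\emph{A larger envelope.} Let $\Gamma'$ be the middle third of $\Gamma$. Let $\ve$ be a small constant, on which $c,C,c_0,c_1$ will not depend. Form $T^*$ from $T$ by replacing $\Gamma'$ with the other three sides of the rectangle $0\le t\le\ve$ over it. Let $U$ be the corresponding envelope of Lemma \ref{poly}, and put $W=U-V\ge0$.

The function $W$ vanishes on $T^*$ and at the contact points of $V$ on $T'$. So it is subharmonic off $T$, and it vanishes outside $T^*$. Also $U\le\ve$ inside $T^*$. Hence, in the unit disc, $W$ is at most $\ve$ times the harmonic measure of $\Gamma'\cup\bar\Gamma'$.

For a lower bound, consider the rectangle $-|\Gamma'|<t<\ve$ over $\Gamma'$. There $U-V_-$ is harmonic and nonnegative. On the outer side it equals $V_+-V_-\ge c\ve$. So $W\ge c\ve$ at the centre of the rectangle. Now $W$ is harmonic in the unit disc off $T'$, and this centre is joined to $1/2$ by a Harnack chain of $O(\log\Lambda)$ discs. Therefore $W(1/2)\ge2\tau$, where $\tau=c_1\ve$. After changing $c_1$ by $o(1)$, we may assume that $\tau n$ is an integer. Harnack's inequality in $|y-1/2|<1/2$ gives
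\[ W(\lambda)\ge2\tau\log(1/\lambda),\qquad 1/2\le\lambda<1. \]

Put $h^*=(1-\tau)U+\tau h_0$ and $\lambda=q^{-\tau R}$. Using \eqref{eq:V} and $h_0(\lambda)\ge\log\lambda$, we obtain
\beq\label{eq:hstar} h^*(\lambda)\ge(\delta-\tau)\log\lambda-o(1),\qquad h^*(0)\le(R-1)\log q+\log\lambda. \eeq
Everywhere $h^*\le V+W$. Within a constant distance of $\Gamma$ we have $V-h_0\ge c_0$, and so $h^*\le V+W-c_0\tau$ there. Fix $\kappa=\min\{c_0c_1/2,r/2\}$, and let $\eta$ be given by \eqref{eq:quiet}. We take $\ve$ small compared with all of these constants.

\emph{The test polynomial.} Let $\xi=\frac13\tau\log(1/\lambda)$. Take the polynomial of degree $(1-\tau)n$ given by Lemma \ref{poly} for $U$, and multiply it by $u_0^{\tau n}$. The product $p$ satisfies $|p|\le e^{n(h^*+\xi)}$, and all $\tilde p_j\ge0$. By \eqref{eq:tilt} and \eqref{eq:hstar},
\[ L(p^\lambda)\ge p(\lambda)\ge\lambda^{\delta n}e^{2\xi n-o(n)}. \]
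We obtain a contradiction by proving that
\beq\label{eq:goal} |L(p^\lambda)|\le\lambda^{\delta n}e^{\xi n+o(n)}. \eeq

The term $k=0$ obeys this bound by \eqref{eq:hstar}. By \eqref{eq:far} with $t_0=\ve$, the terms $k>\bar wn$ contribute at most $\lambda^{\theta n}e^{(C\ve^2+\xi)n+o(n)}$. This is within the bound, because $\log(1/\lambda)\ge c\ve$. Since $\int_0^1b_w(k)\,dw=1/(n+1)$, the other terms sum to
\[ (n+1)\int_0^1dw\ \frac1{2\pi i}\oint\Psi(w,y/\lambda)\,p(y)\,\frac{dy}y, \]
where the contour about $0$ may depend on $w$. By Lemma \ref{apriori}, and because $g_k=0$ for $0<k<\delta n$,
\[ |\Psi(w,y/\lambda)p(y)|\le\lambda^{\delta n}e^{n(E+\xi)+o(n)},\qquad E=h^*(y)-wt+t^2. \]
On $T\setminus(\Gamma'\cup\bar\Gamma')$ we have $E\le0$. We now choose the contours.

\emph{The case $w\ge w_0-r$.} We use $T^*$. At a point $y=e^ty'$ of a new side, with $y'\in\Gamma'$,
\[ E\le(w_+(y')-w)t+C\ve^2-c_0\tau. \]
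This is at most $0$ if $w\ge w_+(y')-\kappa$. Otherwise \eqref{eq:quiet} applies, and
\[ |\Psi(w,y/\lambda)p(y)|\le e^{(-\eta+\ve+\xi)n}\le\lambda^{\delta n}e^{\xi n}. \]

\emph{The case $w<w_0-r$.} We use $T$, with $\Gamma$ replaced by the other three sides of the rectangle $-2\ve/r\le t\le0$ over it. On these sides $w_--w\ge r/2$, so
\[ E\le-r|t|/2+W+C\ve^2-c_0\tau. \]
On the inner side, $W\le\ve=r|t|/2$. The radial sides are at a constant distance from $\Gamma'\cup\bar\Gamma'$, so the harmonic measure bound gives $W\le C\ve^2$ there. Thus $E\le0$ on the whole contour.

This proves \eqref{eq:goal}, and with it Proposition \ref{main}. The standing assumption and its conventions are no longer in force.

\subsection{Proof of Theorem \ref{finite}}
Put $C_0=2C_1$, $d=\lceil\delta n\rceil$ and $q^{Rn}=D_q(n,d)$. Let $P$ be an optimal polynomial, scaled so that $\max_T|P|=1$. On $T'$ we have
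\[ |\tilde P|\le\tilde P(1)=q^nP(0)=q^{Rn}P(1)\le q^{Rn}. \]
So $h=n^{-1}\log|P|$ is $R$-admissible.

We have $\sum_k|P_k|\ge1$, $P(1)>0$, and $P_k\le0$ for $k\ge d$. Hence $\sum_{k<d}|P_k|\ge1/2$, and some $k<\delta n$ has $|P_k|\ge1/(2n)$. Cauchy's estimate gives \eqref{eq:hyp}, because $n^{-1}\log(2n)\le n^{-1/2}\le\Lambda^{-C_1}$. Proposition \ref{main} now gives the theorem.

\subsection{Proof of Theorem \ref{asym}}
The bound involving $\alpha_{LP}$ comes from the argument just given. That argument produces an $R$-admissible $h$ satisfying \eqref{eq:hyp}, with $R$ arbitrarily close to $\alpha_{LP}(\delta)$. Proposition \ref{main} then applies this $h$ at all large lengths.

For $\alpha_{cq}$, let $G$ be as in \eqref{eq:cq}, let $\ve>0$, and put $A=(G^{1/2})^{\otimes l}$. Let $\Pi$ be the spectral projection of $G^{\otimes l}$ onto eigenvalues at least $q^{-l(S(G)+\ve)}$. Let $\Pi_0$ be that of $G_0^{\otimes l}$ onto eigenvalues at most $q^{-l(S(G_0)-\ve)}$; it is block diagonal. The matrix $B=\Pi_0A\Pi\Pi_0$ is positive semidefinite. By the law of large numbers, $\|A-B\|_F\to0$ as $l\to\infty$.

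The kernel $K(x,x')=\|B_{xx'}\|_F^2$ on $\mF^l$ is nonnegative and positive semidefinite. Its total mass tends to $1$, and its mean distance is less than $\delta l$ for large $l$. Since $A\Pi\preceq q^{l(S(G)+\ve)/2}G^{\otimes l}$,
\[ \sum_xK(x,x)\le q^{l(S(G)+\ve)}\,\|\Pi_0G_0^{\otimes l}\|_F^2\le q^{l(S(G)-S(G_0)+2\ve)}. \]

Let $p(y)=\sum K(x,x')y^{d(x,x')}\big/\sum K(x,x')$. All $p_k$ are nonnegative. So are all $\tilde p_j$, because
\[ y^{d(x,x')}=\prod_i\big(u_0+u_1(q\,1[x_i=x_i']-1)\big) \]
and each kernel $q\,1[x_i=x_i']-1$ is positive semidefinite. Thus $h=l^{-1}\log|p|$ is $R$-admissible for $R=1+S(G)-S(G_0)+3\ve$ and large $l$. By Jensen's inequality, $h(r)\ge\delta\log r$ on $(0,1]$.

Proposition \ref{main} gives $\alpha(\delta)\le R-\Lambda^{-C_0}$. The gain does not depend on $G$ or $\ve$, so we may take the infimum. This proves Theorem \ref{asym}.

\section{On the size of the gain}\label{gap}
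Put $\Delta=\min\{\alpha_{LP}(\delta),\alpha_{cq}(\delta)\}-\alpha(\delta)$. We have $\Delta\le\alpha_{EP}(\delta)\le(\theta-\delta)/\theta$. The Gilbert-Varshamov bound gives $\Delta\le H_q(\delta)\le3\sqrt\delta$. If $q$ is the square of a prime power, the bound $\alpha(\delta)\ge1-\delta-1/(\sqrt q-1)$ of \cite{TVZ} gives $\Delta\le1/(\sqrt q-1)$. One of $\delta$, $\theta-\delta$ and $1/q$ is at most $\Lambda^{-1/3}$. Hence, for such $q$ and every $\delta\in(0,\theta)$,
\[ \Lambda^{-C_0}\le\Delta\le3\Lambda^{-1/6}. \]
So a negative power of $\Lambda$ is the correct form for the gain in Theorem \ref{asym}. The best exponent remains open. Our arguments also do not settle Kaipa's conjecture \cite{Kaipa} that $\alpha(x)/(\theta-x)$ is decreasing.

\appendices
\section{Polynomials with positive coefficients}
We prove Lemma \ref{poly}, under the conventions of section \ref{ext}. The argument is a quantitative form of ideas of De Angelis \cite{DA} and of Bergweiler and Eremenko \cite{BE}.

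\emph{Opening gaps.} Let $\gamma$ be a small constant. Remove the constraints within distance $\gamma$ of $0$ and $1$. For part 3, also remove those within distance $\gamma$ of $\partial B\cap T$ and its conjugate. Let $U_\gamma$ be the new envelope. It is at most $C$ on $|y|\le5$.

Suppose that the bound $\psi$ on a remaining arc is H\"older with exponent $\beta$. Let $z$ be a point of that arc. Beurling's harmonic measure estimate in the disc of radius $|u|^{1/2}$ about $z$ gives
\[ U_\gamma(z+u)\le\psi(z)+C|u|^{\beta/2}+C|u|^{1/4},\qquad |u|\le c, \]
with constants independent of $\gamma$. Put $\beta'=\min\{\beta/2,1/4\}$. By maximality, $U_\gamma(\cdot+u)\le U_\gamma+C|u|^{\beta'}$ and $U\le U_\gamma\le U+C\gamma^{\beta'}$. The bounds defining $V$ are Lipschitz. The case $\gamma=0$ thus shows that $V$ is H\"older, and the argument then applies to the modified envelope as well.

\emph{Choosing zeros.} Let $N\ge cn$ be even. Approximate the Riesz measure of $U_\gamma$ by $N$ equal atoms in its support, placed in conjugate pairs. Rounding the masses of the squares in a grid of mesh $N^{-1/4}$ gives a transport error $\Delta_0=O(N^{-1/4})=o(1)$. With a suitable positive leading coefficient, the polynomial $f$ with these zeros satisfies
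\beq\label{eq:approx} N^{-1}\log|f|=U_\gamma+o(1)\ \text{ at constant distance from the support},\qquad N^{-1}\log|f|\le U_\gamma+o(1)\ \text{ on }\mathbb C. \eeq
For the second statement, replace $\log|y-\zeta|$ by $\log\max\{|y-\zeta|,\sqrt{\Delta_0}\}$. This turns $U_\gamma$ into its mean over a circle of radius $\sqrt{\Delta_0}$, and H\"older continuity applies. Taking $N=2\lfloor n/2\rfloor$ proves part 3.

For parts 1 and 2, let $a=\delta/2$ and
\[ p(y)=f(y)\Big(\frac{1+ay}{1+a}\Big)^{n-N}. \]
First choose the constant $1-N/n$ small compared with $\xi$, and then choose $\gamma$ much smaller. Then $|p|\le e^{n(U+\xi)}$ on $\mathbb C$, and $p\ge e^{n(U-\xi/2)}$ on $[-1/(q-1),\infty)$. The zeros of $p$ are at chordal distance at least $c$ from this half-line. The half-line contains the positive axes of both $y$ and $s$.

\emph{Positivity.} Let $U=V$, and put $v=nr/(1+r^2)$. The error in \eqref{eq:approx} is harmonic and symmetric near $[0,\infty]$. There, by Cauchy's estimates, its values at $re^{i\omega}$ and $r$ differ by $o(1)\omega^2v/n$. Away from this neighbourhood, $\omega^2v/n\ge c$. By Lemma \ref{sym}, $U_\gamma(y)\le U_\gamma(|y|)$. The factor $(1+ay)^{n-N}$ therefore gives
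\beq\label{eq:gauss} |p(re^{i\omega})|\le p(r)e^{-cv\omega^2},\qquad r>0,\ |\omega|\le\pi. \eeq

Summing over the zeros shows that the second and third $\omega$-derivatives of $\log p(re^{i\omega})$ are at most $Cv$ in modulus for $|\omega|\le c$. So $k(r)=rp'(r)/p(r)$ increases from $0$ to $n$, and $cv\le rk'(r)\le Cv$. For $0<k<n$ choose $r$ with $k(r)=k$. Then $v\ge c\min\{k,n-k\}$, and in particular $r\in I$.

Suppose that $\min\{k,n-k\}$ exceeds a large constant $C_2$. Laplace's method in Cauchy's integral, with \eqref{eq:gauss} controlling the tails, shows that both $p_kr^k$ and $p_{k-1}r^{k-1}$ equal
\[ p(r)\big/\sqrt{2\pi rk'(r)} \]
up to a relative error $C/\sqrt v\le\xi/8$. This gives the required lower bound for $p_k$.

For $k\le C_2$, we use $p(y/n)=p(0)\exp(by+o(1))$ on discs of constant radius. Here $c\le b\le C$, the lower bound coming from \eqref{eq:gauss}. Cauchy's formula on $|y|=(k+1)/b$ gives $p_k=(1+o(1))p(0)(bn)^k/k!$. The required bound follows with $r=1/n$. The range $n-k\le C_2+1$ is symmetric, and it also gives $p_{k-1}\ge p_k$ for $n-k\le C_2$.

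Now take $r=1-\xi/2$. By convexity, $rV'(r)\le w_-(1)\le\delta+o(1)$. The function $V_\gamma-V$ is harmonic within $\xi/2$ of $r$, so
\[ k(r)\le N\big(\delta+C\gamma^{\beta'}/\xi+o(1)\big)+(n-N)\delta/2<\delta n \]
for small $\gamma$. Thus the saddle point for any $k\ge\delta n$ exceeds $1-\xi/2$. This gives $p_{k-1}\ge(1-\xi)p_k$, and part 2 is proved.

Finally, for either choice of $U$, Lemma \ref{sym} applies to $\tilde U_\gamma$, because $|y|\ge1$ implies $\re s\le0$. Moreover $\tilde p(s)=\tilde f(s)(1+a's)^{n-N}$, where $a'=(q-1-a)/(1+a)$ is a constant. The same saddle point argument gives the lower bounds for $\tilde p_j$. This completes part 1.

\end{document}
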